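\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\h}{\hbar}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Exact eigenfunctions associated to KAM tori]{Exact eigenfunctions associated to KAM tori, without exceptional perturbations}
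\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lagrangian states of KAM theory approximate true eigenfunctions when the frequency map is transcendental. This holds in every dimension, and no perturbation and no small value of Planck's constant has to be discarded. For every small perturbation of such an integrable system, most eigenfunctions are sums of boundedly many Lagrangian states modulo $O(\h^\infty)$. Every closed manifold of dimension at least two carries an open set of metrics, dense among those with an elliptic closed geodesic, for which no eigenbasis is quantum ergodic. We also show that Birkhoff normal forms of KAM tori are spectral invariants. The main tool is the determinant method of Diophantine geometry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the oldest ideas of semiclassical analysis, going back to Einstein and developed by Keller and Maslov, is that stationary quantum states live on invariant tori of the classical flow. Lazutkin \cite{La}, Colin de Verdi\`ere \cite{CdV1} and Popov \cite{Po} showed that the tori of KAM theory carry approximate eigenfunctions, or quasimodes, of infinite order. Guillemin, Uribe and Wang \cite{GUW} extended the underlying symbol calculus from Lagrangian to isotropic submanifolds, with the construction of quasimodes as one of its uses. These constructions all leave open the question raised by Arnold \cite{Ar}: do the true eigenfunctions resemble the quasimodes? If many eigenvalues lie within $O(\h^\infty)$ of each other, they need not resemble them at all.

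Throughout, $(M,g)$ is a closed Riemannian manifold of dimension $n\ge2$ and $P=\h^2\Delta+V$ is a Schr\"odinger operator with smooth coefficients and symbol $H=|\xi|^2+V$. Our aim is to answer Arnold's question for an individual operator. The main hypothesis is that the actions and the frequency ratios of the tori satisfy no polynomial relation of bounded degree (Definition \ref{def:trans}). It is an open condition on finitely many Birkhoff invariants. We obtain three results.

\begin{itemize}
\item \emph{For every sufficiently small perturbation of a nondegenerate integrable system of this kind with finitely many symmetries, every small $\h$ and every eigenbasis, all but a small proportion of the eigenfunctions are sums of boundedly many Lagrangian states modulo $O(\h^\infty)$} (Theorem \ref{thm:near}). This covers all metrics near a non-spherical ellipsoid of revolution. It also covers $n$ pendula with an arbitrary weak coupling, where a single Lagrangian state suffices.
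\item \emph{If a metric has one elliptic closed geodesic whose Birkhoff normal form is nondegenerate and transcendental, then in every eigenbasis a positive proportion of the eigenfunctions scar on individual tori} (Theorem \ref{thm:geod}). Consequently quantum ergodicity fails on a non-empty open set of metrics on every closed manifold.
\item \emph{Two isospectral operators whose transcendental tori fill more than half of phase space share the Birkhoff normal forms of a set of tori of positive measure} (Theorem \ref{thm:inverse}).
\end{itemize}

Earlier results of the first two kinds rest on Hassell's method \cite{Has} of varying a parameter, and they hold for almost every value of it. In this way Colin de Verdi\`ere \cite{CdV2} treated elliptic closed geodesics on surfaces, and Gomes \cite{Go} disproved quantum ergodicity for almost every member of a Gevrey family of KAM operators. Gomes and Hassell \cite{GH}, addressing a question of Zelditch, found semiclassical measures with positive mass on KAM tori for almost every member of such a family when $n=2$. The method does not decide whether a given operator is exceptional. As far as we know, no open set of metrics was known on which quantum ergodicity fails. For perturbations of linear flows on the torus, with a counterterm, see Arnaiz \cite{Arn}. Our third result is an analogue for tori of Guillemin's theorem \cite{Gui} on elliptic closed geodesics. Popov and Topalov \cite{PT} obtained invariants of KAM tori along isospectral deformations; here no deformation is needed.

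We replace the parameter by arithmetic. The quasi-eigenvalues are the values of a smooth function $F$ on a lattice, so a near coincidence between two of them is a lattice point very close to the hypersurface $F(I)=F(I')$. We count such points by the determinant method of Bombieri and Pila \cite{BP}, iterated as in Pila and Wilkie \cite{PW}. Habegger \cite{Hab} studied points close to a definable set in this way. The conclusion, that almost all coincidences come from linear symmetries, is familiar for the values of binary forms \cite{HB}. The final passage from separated quasi-eigenvalues to eigenfunctions is a counting argument of the type used in \cite{AK}, \cite{Ze} and \cite{GH}.

In \S2 we work in action space and prove the lattice point theorem. In \S3 we transfer it to the manifold and derive its consequences for eigenfunctions and for isospectral operators. In \S4 we verify its hypotheses for nearly integrable systems and near elliptic closed geodesics.

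\section{Local theory}

\subsection{The model class}

By an \emph{action domain} $\Omega$ we mean a disjoint union of finitely many bounded open sets, called sheets, each lying in its own copy of $\bbR^n$. Functions on $\Omega$ are real and smooth, with bounded derivatives. We write $|j^s_If|=\max_{|\beta|\le s}|\partial^\beta f(I)|$, and we call $f$ \emph{flat} at $I$ if its Taylor series there is zero. Given a large real number $N$, a \emph{lattice point} is a point whose coordinates lie in $N^{-1}\bbZ$.

Let $D_n\ge2$ be the integer, depending only on $n$, that is fixed in Step 3 of \S2.3. Let $\calR$ be the set of real polynomials $\Pi(I,\omega)$ on $\bbR^n\times\bbR^n$ that have degree at most $D_n$, are homogeneous in $\omega$, and have largest coefficient of modulus one. This set is compact.

\begin{definition}\label{def:trans}
A function $K$ on $\Omega$ is \emph{transcendental} at $I$ if
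\begin{enumerate}
\item[(T1)] for no $\Pi\in\calR$ is the function $x\mapsto\Pi(x,\nabla K(x))$ flat at $I$;
\item[(T2)] for no unit vector $v$ is the function $t\mapsto K(I+tv)-K(I)$ flat at $0$.
\end{enumerate}
\end{definition}

Both conditions depend only on the Taylor series of $K$ at $I$, and they are invariant under affine changes of coordinates. Condition (T2) holds whenever the level set of $K$ has definite second fundamental form. In examples one checks (T1) in all degrees, so the value of $D_n$ plays no role.

If $K$ is transcendental at every point of a compact set $\Omega_0\subset\Omega$, then by compactness there are $r\ge1$ and $c>0$ such that
\begin{equation}\label{eq:quant}
|j^r_I\,\Pi(\cdot,\nabla K)|\ge c,\qquad \max_{1\le i\le r}|\partial_v^iK(I)|\ge c
\qquad(\Pi\in\calR,\ |v|=1)
\end{equation}
for all $I\in\Omega_0$. These inequalities persist, with a smaller $c$, when $I$ and the $(r+1)$-jet of $K$ are changed slightly.

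\begin{definition}
An \emph{$(s,\sigma)$-symmetry} of $K$ from $I$ to $I'$ is an invertible affine map $\phi$ with $\phi(I)=I'$ and
\[
|j^s_I(K\circ\phi-K)|\le\sigma,\qquad |j^s_{I'}(K\circ\phi^{-1}-K)|\le\sigma .
\]
The two points may lie in different sheets. A \emph{symmetry} is a map that is an $(s,0)$-symmetry for all $s$. We let $B(K,\Omega_0)$ be the supremum, over $I\in\Omega_0$, of the number of symmetries from $I$ to points of $\Omega_0$.
\end{definition}

The distance between two such maps starting at $I$ is $|\phi_1(I)-\phi_2(I)|+\norm{d\phi_1-d\phi_2}$ if they end in the same sheet, and infinity otherwise.

\begin{lemma}\label{lem:rigid}
Let $K$ be transcendental on the compact set $\Omega_0$. Then $B=B(K,\Omega_0)$ is finite. There are a compact neighborhood $\Omega_1\subset\Omega$ of $\Omega_0$ and positive constants $r,c,s_0,\sigma_0,C_0$ such that, whenever $\norm{F-K}_{C^{s_0}}\le\sigma_0$:
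\begin{enumerate}
\item $F$ satisfies \eqref{eq:quant} on $\Omega_1$.
\item Every $(s_0,\sigma_0)$-symmetry of $F$ between points of $\Omega_1$ has $\norm{d\phi^{\pm1}}\le C_0$.
\item If $0\le\sigma\le\sigma_0$, then among any $B+1$ $(s_0,\sigma)$-symmetries of $F$ from one point of $\Omega_1$ to points of $\Omega_1$, two are at distance at most $C_0\sigma$.
\end{enumerate}
In particular $B(F,\Omega_1)\le B$.
\end{lemma}

\begin{proof}
Choose a compact neighborhood $\Omega_2$ of $\Omega_0$ on which \eqref{eq:quant} holds, with fixed $r$ and $c$, for all $F$ close to $K$ in $C^{r+2}$. Consider $(r,\sigma)$-symmetries of such an $F$ between points of $\Omega_2$, with $\sigma$ small. For a unit vector $v$,
\[
c\le\max_{1\le i\le r}|\partial^i_vF(I)|\le C\max_{1\le i\le r}|d\phi\,v|^i+C\sigma .
\]
So $|d\phi\,v|$ is bounded below. The same is true of $\phi^{-1}$, which gives (2).

Let $\phi_1,\phi_2$ be two such maps starting at $I$, at a small distance $\tau>0$, and put $I_1=\phi_1(I)$. Then $\psi=\phi_2\circ\phi_1^{-1}=\mathrm{id}+\tau Y$, where $Y$ is an affine vector field whose largest coefficient is comparable to one. The function
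\[
F\circ\psi-F=(F\circ\phi_2-F\circ\phi_1)\circ\phi_1^{-1}
\]
has $r$-jet $O(\sigma)$ at $I_1$. By Taylor's formula this jet differs by $O(\tau^2)$ from that of $\tau\,Y\cdot\nabla F$. Apply \eqref{eq:quant} to a multiple of $\Pi(x,\omega)=Y(x)\cdot\omega$. We get $\tau\le C(\sigma+\tau^2)$. Hence, for a suitable $C_0$, any two of our maps satisfy
\begin{equation}\label{eq:dich}
\tau\le C_0\sigma\qquad\text{or}\qquad\tau\ge1/C_0 .
\end{equation}
With $F=K$ and $\sigma=0$, this says that the symmetries starting at a point form a separated subset of a bounded set. So $B<\infty$.

Suppose that for every large $j$ statement (3) fails with $s_0=j$, $\sigma_0=1/j$, and $\Omega_1$ the closed $1/j$-neighborhood of $\Omega_0$. By \eqref{eq:dich} the $B+1$ offending maps are at mutual distance at least $1/C_0$. Along a subsequence they converge to $B+1$ distinct symmetries of $K$ from a point of $\Omega_0$ to points of $\Omega_0$. This contradicts the definition of $B$.
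\end{proof}

In action-angle variables an integrable quantum Hamiltonian is a Fourier multiplier, and its eigenvalues are the values of a function at lattice points. The main theorem of this section describes their near multiplicities.

\begin{theorem}\label{thm:local}
In the situation of Lemma \ref{lem:rigid}, let $F_N\to K$ in $C^\infty$ as $N\to\infty$, and let $s\ge s_0$. There are a constant $A$ and sets $\calX_N$ of $O(N^{n-1/3})$ lattice points such that, for all large $N$:
\begin{enumerate}
\item[(a)] If $I,I'\in\Omega_1\setminus\calX_N$ are lattice points and $|F_N(I)-F_N(I')|\le N^{-A}$, then $F_N$ has an $(s,N^{-2})$-symmetry from $I$ to $I'$.
\item[(b)] An interval of length $N^{-A}$ contains $F_N(I)$ for at most $B$ lattice points $I\in\Omega_1\setminus\calX_N$.
\end{enumerate}
\end{theorem}

\subsection{Lattice points in semialgebraic sets}

A semialgebraic set has \emph{complexity} at most $L$ if it is a Boolean combination of at most $L$ polynomial inequalities of degree at most $L$. Closures, projections and sets of critical values of projections have complexity bounded in terms of $L$ and the ambient dimension \cite{BCR}. A semialgebraic subset of $\bbR^k$ of dimension less than $k$ lies in the zero set of a non-zero polynomial, of degree bounded in terms of its complexity. It therefore has $O(N^{k-1})$ lattice points in a fixed cube.

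We quote two further results.
\begin{itemize}
\item \emph{The Yomdin--Gromov lemma} \cite{Gr}, \cite{PW}. For every $b$, a semialgebraic set of dimension at most $l$ and complexity at most $L$ in a fixed cube is covered by the images of $O_{b,L}(1)$ maps from $(0,1)^l$ with $C^b$ norm $O(1)$.
\item \emph{Pila's bound} \cite{Pi}. An irreducible affine variety in $\bbC^{2n}$, defined over $\bbR$, of dimension $n$ and degree $e$, has $O_{n,e,\epsilon}(R^{n-1+1/e+\epsilon})$ integer points of size at most $R$.
\end{itemize}

Fix $\epsilon=1/(30n)$. The next lemma is the determinant estimate of \cite{BP} and \cite{PW}, with room for a small error.

\begin{lemma}\label{lem:det}
There are $d$ and $a$, depending only on $n$, with the following property. Let $1\le k\le2n$, and let $W$ be a semialgebraic set of dimension less than $k$ and complexity at most $L$ in a fixed cube of $\bbR^k$. For large $N$, the lattice points within $N^{-a}$ of $W$ lie on $O_L(N^\epsilon)$ hypersurfaces $Q(Nx)=0$. Here $Q\ne0$ has degree at most $d$ and integer coefficients of size $O(N^a)$.
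\end{lemma}

\begin{proof}
If $k=1$ then $W$ is finite and the claim is clear, so let $k\ge2$. Let $\mu=\binom{d+k}{k}$ be the number of monomials $x^\alpha$ of degree at most $d$. Let $w$ be the least possible sum of the degrees of $\mu$ distinct monomials in $k-1$ variables. Then $w\ge c_k\mu^{k/(k-1)}$ and $\mu\ge d^k/k!$, so $w/(d\mu)\to\infty$ with $d$. Fix $d$ such that $\epsilon w/k>d\mu$, and take $a>d\mu$.

Cover $W$ by $O_L(1)$ maps $\psi$ from $(0,1)^{k-1}$ that are bounded in $C^w$. Cut their domains into $O(N^\epsilon)$ cubes of side at most $\rho=N^{-\epsilon/k}$. Let $t_1,\dots,t_\mu$ lie in one cube, with center $t_0$. Up to errors $O(\rho^w)$, the functions $\psi(t)^\alpha$ are polynomials in $t-t_0$ with bounded coefficients. The Cauchy--Binet formula then gives $\det(\psi(t_i)^\alpha)=O(\rho^w)$. If $x_i$ are lattice points with $|x_i-\psi(t_i)|\le2N^{-a}$, it follows that
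\[
\det(x_i^\alpha)=O(\rho^w+N^{-a})=o(N^{-d\mu}).
\]
This determinant is an integer multiple of $N^{-\sum|\alpha|}\ge N^{-d\mu}$, so it vanishes.

Thus the integer matrix $((Nx)^\alpha)$, with one row for each lattice point near the image of the cube, has rank less than $\mu$. Cramer's rule gives a non-zero integer vector of size $O(N^{d\mu})$ in its kernel. Its entries are the coefficients of $Q$. Finally, take the largest $d$ and $a$ over all $k\le 2n$.
\end{proof}

By a \emph{system} we mean a map $G(z)=(Q_1(Nz),\dots,Q_m(Nz))$ on $\bbR^{2n}$, where $0\le m\le 2n$ and the $Q_i$ have degree at most $d$ and integer coefficients of size $O(N^a)$. Its regular zero set
\[
Z_G=\{z\in\bbR^{2n}\;;\;G(z)=0,\ \operatorname{rank}dG(z)=m\}
\]
is a manifold of dimension $2n-m$.

\begin{lemma}\label{lem:block}
Let $S$ be a semialgebraic set of complexity at most $L$ in a fixed cube of $\bbR^{2n}$. For large $N$ there is a family of $O_L(N^{2n\epsilon})$ systems such that every lattice point $z\in S$ has the following property for some member $G$:
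\begin{equation}\label{eq:block}
z\in Z_G,\ \text{and the connected component of $z$ in }\{z'\in Z_G\;;\;|z'-z|<N^{-a}\}\text{ lies in }S.
\end{equation}
\end{lemma}

\begin{proof}
Start with the empty system, for which $Z_G=\bbR^{2n}$. Suppose that a system $G$ with $m$ equations has been constructed, and that $z\in S\cap Z_G$ is a lattice point for which \eqref{eq:block} fails. Then $k=2n-m\ge1$, and $z$ is within $N^{-a}$ of the boundary $W$ of $S\cap Z_G$ relative to $Z_G$. This is a semialgebraic set of bounded complexity and of dimension less than $k$.

Choose a coordinate projection $\pi:\bbR^{2n}\to\bbR^k$ that is injective on $T_zZ_G$. By Lemma \ref{lem:det} applied to $\pi(W)$, one of $O(N^\epsilon)$ non-zero polynomials $Q$ vanishes at $N\pi(z)$. After replacing $Q$ by one of its partial derivatives, we may assume that it vanishes there and its gradient does not. Append $Q(N\pi(\cdot))$ to $G$. The new system has rank $m+1$ at $z$.

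In this way each system gives rise to $O(N^\epsilon)$ new ones, and the process stops after at most $2n$ steps.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Part (b) follows from (a) and Lemma \ref{lem:rigid}(3), because distinct lattice points are at distance at least $N^{-1}>C_0N^{-2}$. We prove (a).

Write $F=F_N$. Exponents written $O(1)$ depend only on $n$, and in particular not on $A$, which will be taken large in terms of $n$, $r$ and $s$. We use the following consequence of Taylor's formula, valid for $0<\rho\le1$:
\begin{equation}\label{eq:jet}
|j^l_If|\le C_l\Big(\rho^{-l}\sup_{|x-I|\le\rho}|f|+\rho\sup_{|x-I|\le\rho}|\nabla^{l+1}f|\Big).
\end{equation}

\smallskip\noindent\emph{Step 1: the systems.}
Cover $\Omega_1$ by $O(N^{n\epsilon})$ cubes of side $N^{-\epsilon}$. On each cube $F$ differs by at most $N^{-A}$ from a Taylor polynomial $\tilde F$ whose degree depends only on $n$ and $A$. For each pair of cubes apply Lemma \ref{lem:block} to the set of $(x,x')$ in their product with $|\tilde F(x)-\tilde F(x')|\le3N^{-A}$.

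We obtain $O(N^{4n\epsilon})=O(N^{2/15})$ systems. Every pair of lattice points $(I,I')$ in $\Omega_1$ with $|F(I)-F(I')|\le N^{-A}$ lies on one of the manifolds $Z_G$, in such a way that
\begin{equation}\label{eq:small}
|F(x)-F(x')|\le5N^{-A}
\end{equation}
on the component described in \eqref{eq:block}.

\smallskip\noindent\emph{Step 2: the exceptional set.}
For each system we put two kinds of lattice points of $\Omega_1$ into $\calX_N$.

The first kind are the critical values of the two projections $Z_G\to\bbR^n$. If $\dim Z_G<n$ this means their entire images. By Sard's theorem the critical values form a semialgebraic set of dimension less than $n$, which contains $O(N^{n-1})$ of our points.

The second kind occurs only when $m=n$. Each point of $Z_G$ then lies on a unique irreducible component of the complex zero set of $G$, and this component has dimension $n$ and is defined over $\bbR$. By B\'ezout's inequality the degrees of these components add up to at most $d^n$. We discard both projections of every lattice point of $\Omega_1\times\Omega_1$ that lies on such a component of degree at least two. By Pila's bound there are $O(N^{n-1/2+1/30})$ of them.

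Summing over the systems gives $\#\calX_N=O(N^{n-1/3})$.

Now let $(I,I')$ be as in (a), and let $G$ be its system. Both projections of $Z_G$ are submersions at $(I,I')$. So $m\le n$, and the $m\times n$ matrices $\partial_xG$ and $\partial_{x'}G$ have rank $m$ at that point. Their entries are integer multiples of $N$, so each has an $m\times m$ minor of modulus at least one. The coefficients of $G$ are at most $N^{O(1)}$.

We can therefore apply the implicit function theorem in a box centered at $(I,I')$ with sides $N^{-O(1)}$ and diameter less than $N^{-a}$. In this box $Z_G$ is a graph
\begin{equation}\label{eq:graph}
x'=\phi(x,y),
\end{equation}
where $y$ stands for $n-m$ of the coordinates $x'$, with value $y_0$ at $I'$. The graph is defined for $|x-I|,|y-y_0|\le2\eta$, with $\eta=N^{-O(1)}\le N^{-1}$. The first two derivatives of $\phi$ are at most $N^{O(1)}$. Since the graph is connected, \eqref{eq:small} holds on it.

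\smallskip\noindent\emph{Step 3: the case $m<n$ does not occur.}
Suppose $m<n$. Cramer's rule gives a polynomial vector $v(x,x')\in\bbR^n$, built from minors of $\partial_xG$, with $\partial_xG\cdot v=0$ and $|v(I,I')|\ge1$. (If $m=0$, take a constant unit vector.) After shrinking the box by a factor $N^{-O(1)}$ we have $|v|\ge1/2$ in it.

The function $F(x)-F(\phi(x,y))$ is $O(N^{-A})$ and its second derivatives are at most $N^{O(1)}$. By \eqref{eq:jet} with $l=1$ and $\rho=N^{-A/2}$, its gradient is at most $N^{O(1)-A/2}$ for $|x-I|\le\eta$, $y=y_0$. The vector $(v,0)$ is tangent to $Z_G$, and the derivative of $F(x)-F(x')$ along it is $v\cdot\nabla F(x)$. With $v_0(x)=v(x,\phi(x,y_0))$ we conclude that
\begin{equation}\label{eq:res}
|v_0(x)\cdot\nabla F(x)|\le N^{O(1)-A/2}\qquad\text{for }|x-I|\le\eta .
\end{equation}

Consider the set
\[
\{(x,\omega)\in\bbR^{2n}\;;\;|x-I|\le\eta,\ v_0(x)\cdot\omega=0\}.
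\]
It is semialgebraic of dimension $2n-1$. Its description involves only $G$, $v$ and a box, so its complexity is bounded in terms of $n$ alone. It therefore lies in the zero set of a non-zero polynomial $\Pi$ whose degree is bounded in terms of $n$. \emph{We take $D_n$ to be such a bound.} The set is invariant under dilations in $\omega$, so we may replace $\Pi$ by a non-zero homogeneous part in $\omega$ and assume $\Pi\in\calR$.

Since $\Pi(x,\cdot)$ vanishes on the hyperplane orthogonal to $v_0(x)$, \eqref{eq:res} gives
\[
|\Pi(x,\nabla F(x))|\le N^{O(1)-A/2}\qquad\text{for }|x-I|\le\eta .
\]
The derivatives of the left-hand function are bounded independently of $N$. By \eqref{eq:jet},
\[
|j^r_I\,\Pi(\cdot,\nabla F)|\le C\big(\eta^{-r}N^{O(1)-A/2}+\eta\big).
\]
For large $A$ this tends to zero, which contradicts \eqref{eq:quant}.

\smallskip\noindent\emph{Step 4: the case $m=n$.}
By Step 2 the component through $(I,I')$ has degree one. Hence the map $\phi$ in \eqref{eq:graph}, which now depends on $x$ only, is affine. It is invertible, and $\norm{d\phi^{\pm1}}\le N^{O(1)}$ by Cramer's rule.

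So there is $b=O(1)$ such that, for $|x-I|\le N^{-b}$, the function $f=F\circ\phi-F$ satisfies $|f|\le5N^{-A}$ and $|\nabla^{s+1}f|\le CN^{b(s+1)}$. Apply \eqref{eq:jet} with $l=s$ and $\rho=N^{-b(s+1)-3}$. For large $A$ and $N$ we get $|j^s_If|\le N^{-2}$. The same argument applies to $\phi^{-1}$ at $I'$. This proves (a). \qed

\section{Global theory}

\subsection{KAM families and their states}

We return to $P=\h^2\Delta+V$. Fix a compact interval $J$ and put
\[
\calV=(2\pi)^{-n}\operatorname{vol}H^{-1}(J).
\]
The level sets of $H$ have measure zero, so by Weyl's law $P$ has $(\calV+o(1))\h^{-n}$ eigenvalues in $J$. We refer to \cite{Zw} for this and for semiclassical measures. Write $\bbT^n=\bbR^n/2\pi\bbZ^n$.

\begin{definition}
A \emph{KAM family} for $H$ consists of an action domain $\Omega$ whose sheets are balls, a symplectic embedding $\chi:\bbT^n\times\Omega\to T^*M$, a function $K$ on $\Omega$ and a compact set $E\subset\Omega$ such that:
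\begin{enumerate}
\item $H\circ\chi(\theta,I)-K(I)$ is flat on $\bbT^n\times E$.
\item For some $\delta,\tau>0$, one has $|\nu\cdot\nabla K(I)|\ge\delta|\nu|^{-\tau}$ for all $I\in E$ and $\nu\in\bbZ^n\setminus\{0\}$.
\end{enumerate}
The family is \emph{transcendental} if $K$ is transcendental at every point of $E$.
\end{definition}

We put $\Lambda_I=\chi(\bbT^n\times\{I\})$. For $I\in E$ this is an invariant torus, and the Taylor series of $K$ at $I$ is its Birkhoff normal form. We always assume that $K(E)$ lies in the interior of $J$, so the tori fill the proportion $|E|/\calV$ of $H^{-1}(J)$. After translating the sheets we may assume that $\chi^*(\xi\,dx)-I\,d\theta$ is exact.

Let $\vartheta\in\bbZ^n$ be the Maslov class of the tori of a sheet. The relevant Bohr--Sommerfeld actions are
\[
\calL_\h=\{I\in\h(\bbZ^n+\vartheta/4)\;;\;\operatorname{dist}(I,E)\le\h^{1/2}\}.
\]
They are lattice points in the sense of \S2, with $N=4/\h$. Since $E$ is compact,
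\begin{equation}\label{eq:count}
\h^n\sum_{I\in\calL_\h}\delta_I\ \longrightarrow\ 1_E\,dI\qquad\text{weakly.}
\end{equation}

The following is due to Colin de Verdi\`ere \cite{CdV1}; see also \cite{La} and \cite{Po}. We recall the construction because we need the smoothness of $K_\h$.

\begin{proposition}\label{prop:quasi}
There are functions $K_\h$ on $\Omega$ with $K_\h\to K$ in $C^\infty$, and Lagrangian states $u_I$ associated to the tori $\Lambda_I$, $I\in\calL_\h$, such that, uniformly,
\[
(P-K_\h(I))u_I=O_{L^2}(\h^\infty),\qquad\inner{u_I}{u_{I'}}=\delta_{II'}+O(\h^\infty).
\]
\end{proposition}

\begin{proof}
States belonging to different sheets will have disjoint wave-front sets, so we may treat one sheet at a time. The functions $e_I=(2\pi)^{-n/2}e^{iI\cdot\theta/\h}$, $I\in\h(\bbZ^n+\vartheta/4)$, form an orthonormal basis of sections of a flat line bundle on $\bbT^n$. The map $\chi$ is quantized by a Fourier integral operator $U$ on these sections, microlocally unitary near $\bbT^n\times E$. There $U^*PU$ is pseudodifferential with principal symbol $H\circ\chi$.

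Work modulo symbols that are flat on $\bbT^n\times E$. They form an ideal that is closed under differentiation. Suppose that, for some $j\ge1$, the Weyl symbol of $U^*PU$ is
\[
K(I)+\dots+\h^{j-1}K_{j-1}(I)+\h^jp(\theta,I)+O(\h^{j+1}).
\]
Let $p_\nu(I)$ be the Fourier coefficients of $p$. Let $\zeta$ be a smooth even function that vanishes near $0$ and equals one outside $[-\frac12,\frac12]$. The series
\[
f=\sum_{\nu\ne0}\zeta\big(\delta^{-1}|\nu|^\tau\nu\cdot\nabla K\big)\,\frac{p_\nu(I)\,e^{i\nu\cdot\theta}}{i\,\nu\cdot\nabla K}
\]
converges in $C^\infty$ to a real function, and $\nabla K\cdot\partial_\theta f-(p-p_0)$ is flat on $\bbT^n\times E$. Replacing $U$ by $U\exp(-i\h^{j-1}f^w)$ replaces $p$ by $K_j=p_0$.

By induction and Borel summation we obtain $U$ and $K_\h\sim K+\sum\h^jK_j$ such that $U^*PU-K_\h(\h D_\theta)$ has a flat symbol. Such an operator is $O(\h^\infty)$ on $e_I$ for $I\in\calL_\h$. Take $u_I=Ue_I$.
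\end{proof}

\subsection{From quasimodes to modes}

For each $\h$, let $\{\varphi_j\}$ be an arbitrary orthonormal basis of eigenfunctions for the eigenvalues of $P$ in $J$.

\begin{theorem}\label{thm:main}
Suppose that $H$ has a transcendental KAM family, and let $B=B(K,E)$. The following hold as $\h\to0$.
\begin{enumerate}
\item[(a)] At least $\big(|E|-B(\calV-|E|)-o(1)\big)\h^{-n}$ of the $\varphi_j$ are, modulo $O_{L^2}(\h^\infty)$, linear combinations of at most $B$ of the states $u_I$.
\item[(b)] Let $R\ge1$. To at least $\big(|E|-B\calV/R-o(1)\big)\h^{-n}$ points $I\in\calL_\h$ one can assign an eigenfunction $\varphi_j$ with
\[
|\inner{\varphi_j}{u_I}|^2\ge\frac1{2R},
\]
in such a way that no eigenfunction is used more than $B$ times.
\item[(c)] For almost every $I\in E$, some semiclassical measure of the $\varphi_j$ gives positive mass to $\Lambda_I$.
\end{enumerate}
\end{theorem}

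\begin{proof}
Apply Theorem \ref{thm:local} with $\Omega_0=E$, $N=4/\h$, $F_N=K_\h$ and $s=s_0$. Call $I$ and $u_I$ \emph{good} if $I\in\calL_\h\setminus\calX_N$. By \eqref{eq:count} there are $(|E|+o(1))\h^{-n}$ good states.

Divide the eigenvalues in $J$ into clusters by cutting at every gap longer than $N^{-A-n-1}$. By Weyl's law each cluster has diameter $O(N^{-A-1})$. For $I\in\calL_\h$, the number $K_\h(I)$ is within $O(\h^\infty)$ of exactly one cluster, and we say that $u_I$ belongs to it. The rest of the spectrum is at distance at least $\frac12N^{-A-n-1}$ from $K_\h(I)$. By the spectral theorem, $u_I$ lies within $O(\h^\infty)$ of the span of the eigenfunctions of its cluster.

For a cluster $\calC$, let $d_\calC$ be its total multiplicity and $b_\calC$ the number of good states belonging to it. Theorem \ref{thm:local}(b) gives $b_\calC\le B$, and almost orthogonality gives $b_\calC\le d_\calC$. Moreover
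\begin{equation}\label{eq:sums}
\sum_\calC d_\calC=(\calV+o(1))\h^{-n},\qquad\sum_\calC b_\calC=(|E|+o(1))\h^{-n}.
\end{equation}

If $d_\calC=b_\calC$, the good states of $\calC$ form an orthonormal basis of its spectral subspace up to $O(\h^\infty)$. Every eigenfunction of $\calC$ then has the form stated in (a). By \eqref{eq:sums} there are at most $(\calV-|E|+o(1))\h^{-n}$ other clusters, and each holds at most $B$ good states. This proves (a).

At most $(\calV/R+o(1))\h^{-n}$ clusters have $d_\calC>R$, and again each holds at most $B$ good states. If a good state $u_I$ belongs to a cluster with $d_\calC\le R$, then one of the $\varphi_j$ in that cluster has $|\inner{\varphi_j}{u_I}|^2\ge1/(2R)$. This proves (b).

For (c), fix a sequence $\h\to0$ and let $E_R\subset E$ be the closed set of limit points of the actions in (b). By \eqref{eq:count}, $|E_R|\ge|E|-B\calV/R$. Suppose that such actions $I$ tend to $I_0$, and that the corresponding $\varphi_j$ have a semiclassical measure $\mu$. If $f\in C_c^\infty(T^*M)$ is real and equals one near $\Lambda_{I_0}$, then $f^wu_I=u_I+O(\h^\infty)$. Hence
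\[
\int f^2\,d\mu=\lim\norm{f^w\varphi_j}^2\ge\limsup|\inner{f^w\varphi_j}{u_I}|^2\ge\frac1{2R}.
\]
Therefore $\mu(\Lambda_{I_0})\ge1/(2R)$. Now let $R\to\infty$.
\end{proof}

Recall that an eigenbasis of $\Delta$ is \emph{quantum ergodic} if a subsequence of density one has Liouville measure on $S^*M$ as its only quantum limit.

\begin{corollary}\label{cor:qe}
Suppose that $H=|\xi|^2$ has a transcendental KAM family with $|E|>0$. There is $c>0$ such that every orthonormal eigenbasis of $\Delta$ has a subsequence of positive lower density, each of whose quantum limits gives mass at least $c$ to some invariant Lagrangian torus. In particular no eigenbasis is quantum ergodic.
\end{corollary}

\begin{proof}
Take $V=0$, $J\subset(0,\infty)$ and $R=2B\calV/|E|$. For every small $\h$, part (b) selects at least $|E|\h^{-n}/(3B)$ eigenfunctions among the first $O(\h^{-n})$. The union of these selections has positive lower density. By the proof of (c), each of its quantum limits gives mass at least $1/(2R)$ to a torus $\Lambda_{I_0}$, rescaled to lie in $S^*M$. Since $n\ge2$, that torus has Liouville measure zero.
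\end{proof}

\begin{remark}
Some arithmetic hypothesis is necessary. On the standard flat torus, $K=|I|^2$ is nondegenerate but satisfies the relation $I_1\omega_2=I_2\omega_1$. For $n\ge5$ the multiplicities of the eigenvalues tend to infinity. A finite Fourier transform in each eigenspace then produces an eigenbasis whose inner products with all the states $e_I$ tend to zero. So (b) fails.
\end{remark}

\subsection{Spectral invariance of the normal forms}

Theorem \ref{thm:local} also applies to coincidences between the quasi-eigenvalues of two different operators.

\begin{theorem}\label{thm:inverse}
Let $P$ and $P'$ be Schr\"odinger operators on closed $n$-manifolds, with transcendental KAM families $(K,E)$ and $(K',E')$. Suppose that they have the same eigenvalues in $J$, with multiplicity, along a sequence $\h\to0$. Then for all $I$ in a subset of $E$ of measure at least $|E|+|E'|-\calV$ there are $I'\in E'$ and $L\in GL(n,\bbR)$ such that
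\[
K(I+x)=K'(I'+Lx)\qquad\text{as formal power series in }x.
\]
\end{theorem}

\begin{proof}
Regard $K$ and $K'$ as one function on the disjoint union of the two action domains, and apply Theorem \ref{thm:local} with $\Omega_0=E\sqcup E'$ and any $s\ge s_0$. Form the clusters of the common spectrum as above.

By \eqref{eq:sums} for $P'$, the clusters without a good state of $P'$ have total multiplicity at most $(\calV-|E'|+o(1))\h^{-n}$. Hence at least $(|E|+|E'|-\calV-o(1))\h^{-n}$ good states of $P$ share a cluster with a good state of $P'$. By Theorem \ref{thm:local}(a), each such pair of actions is joined by an $(s,N^{-2})$-symmetry. Its linear part satisfies $\norm{L^{\pm1}}\le C_0$, where $C_0$ does not depend on $s$.

Let $E_s$ be the set of $I\in E$ for which the asserted identity holds through order $s$, with some $I'\in E'$ and some $L$ obeying this bound. The set $E_s$ is compact and contains all limit points of the actions just found. By \eqref{eq:count}, $|E_s|\ge|E|+|E'|-\calV$. The sets $E_s$ decrease, so their intersection satisfies the same bound. On the intersection, compactness provides $I'$ and $L$ that work for all $s$.
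\end{proof}

\section{Applications}

We use the KAM theorem in the following form, which is contained in P\"oschel's Whitney-smooth version of it \cite{Poe}; see also \cite{La} and \cite{PT}.

\begin{theorem}[KAM]\label{thm:kam}
Let $K_0$ be real analytic near a closed ball $\calB_0$, and let $\nabla K_0$ be a diffeomorphism there. For every $s$ there are $\ell=\ell(n,s)\ge s$ and $C=C(K_0,s)$ with the following property. Let $\calB\subset\calB_0$ be a ball of radius $\varrho$, let $0<\delta<\min(1,\varrho)/C$, and let $H$ be a smooth function on $\bbT^n\times\calB$ with $\norm{H-K_0}_{C^\ell}\le\delta^\ell$. Then $H$ has a KAM family in $\bbT^n\times\calB$, whose action domain is the concentric ball of radius $\varrho-C\delta$, with
\[
\norm{K-K_0}_{C^s}\le\delta,\qquad|\calB\setminus E|\le C\delta\varrho^{n-1}.
\]
\end{theorem}

\subsection{Perturbations of integrable systems}

Let $H_0=|\xi|^2_{g_0}+V_0$ be integrable in the window $J$. By this we mean that a non-empty open subset of full measure in $H_0^{-1}(\operatorname{int}J)$ is identified symplectically with $\bbT^n\times\Omega$, where $\Omega$ is an action domain and $H_0=K_0(I)$.

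\begin{theorem}\label{thm:near}
Suppose that $K_0$ is real analytic and transcendental on $\Omega$, that $\det K_0''\ne0$ there, and that $B=B(K_0,\Omega)$ is finite. For every $\kappa>0$ there is a $C^\infty$ neighborhood of $(g_0,V_0)$ with the following property. For every $(g,V)$ in it, every sufficiently small $\h$ and every orthonormal eigenbasis, a proportion at least $1-\kappa$ of the eigenfunctions with eigenvalue in $J$ have the form
\[
\varphi_j=\sum_{i=1}^Bc_i\,u_{I_i}+O_{L^2}(\h^\infty).
\]
Here the $u_I$ are the Lagrangian states of a KAM family of the perturbed system.
\end{theorem}

\begin{proof}
Let $\kappa'>0$. By Vitali's covering theorem, finitely many disjoint closed balls, on each of which $\nabla K_0$ is a diffeomorphism, cover $\Omega$ up to measure $\kappa'$. Let $\Omega_0$ be a union of slightly smaller concentric closed balls that covers $\Omega$ up to measure $2\kappa'$. Take open balls of intermediate radius as a new action domain. Let $s_0$ and $\sigma_0$ be given by Lemma \ref{lem:rigid} for $K_0$ and $\Omega_0$.

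Apply Theorem \ref{thm:kam} in each of the original balls, with $s=s_0$ and a small $\delta\le\sigma_0$, and intersect the resulting set with $\Omega_0$. For all $(g,V)$ close to $(g_0,V_0)$ we obtain a KAM family with $E\subset\Omega_0$ and $\calV-|E|\le3\kappa'$. By Lemma \ref{lem:rigid} it is transcendental and $B(K,E)\le B$. Theorem \ref{thm:main}(a) gives at least $(\calV-3(B+1)\kappa'-o(1))\h^{-n}$ eigenfunctions of the stated form. It remains to take $\kappa'$ small.
\end{proof}

\begin{remark}
By Lemma \ref{lem:rigid}, $B$ is automatically finite if $K_0$ extends to a transcendental function near the closure of each sheet. The families in the proof fill most of phase space, so Theorem \ref{thm:inverse} applies to any two isospectral operators near the integrable one. We make no claim about the remaining proportion $\kappa$ of the eigenfunctions.
\end{remark}

\subsection{Two examples}

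We write $\mathbf K(z)$ and $\mathbf E(z)$ for the complete elliptic integrals with parameter $z$.

\subsubsection{Coupled pendula}

On $M=\bbT^n$ let
\[
H_0=\sum_j(\xi_j^2-a_j\cos x_j),\qquad0<a_1<\dots<a_n .
\]
Let $J$ be a compact interval of positive length in $(-\sum a_j,\ 2a_1-\sum a_j)$, so that every pendulum oscillates.

\begin{corollary}
Theorem \ref{thm:near} applies to $H_0$ with $B=1$. In particular, for any smooth real $W$ and every sufficiently small $\varepsilon$, most eigenfunctions of $\h^2\Delta-\sum a_j\cos x_j+\varepsilon W$ with eigenvalue in $J$ are single Lagrangian states modulo $O(\h^\infty)$.
\end{corollary}

\begin{proof}
We have $K_0=\sum k_j(I_j)$. The inverse function $I_j(e)$ of $k_j$ has derivative a positive multiple of $\mathbf K((e+a_j)/2a_j)$. Since $\mathbf K'>0$ we get $k_j''<0$. This gives the nondegeneracy of $K_0''$ and (T2).

At the separatrix $k_j'$ tends to zero like the reciprocal of a logarithm, so it is not an algebraic function. Every arc of its graph is therefore Zariski dense in $\bbR^2$. A product of such arcs is Zariski dense in $\bbR^{2n}$, which gives (T1).

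Let $\phi$ be a symmetry. By analyticity $K_0\circ\phi=K_0$ on an open set. At a point where no $k_j'''$ vanishes, the matrices $(K_0'')^{-1}\partial_vK_0''$, $v\in\bbR^n$, are exactly the diagonal matrices. Differentiating the identity three times shows that $d\phi$ conjugates diagonal matrices into diagonal matrices. Hence $\phi$ permutes and rescales the coordinates. For each $j$ we get an identity $k_i(\alpha x+\beta)=k_j(x)+e_0$, that is, $I_i'(e+e_0)=\alpha I_j'(e)$.

The complete analytic continuation of $I_j'$ has the finite singular points $\pm a_j$ and no others. Thus $a_i=a_j$ and $e_0=0$. It follows that $i=j$, $\alpha=1$ and $\beta=0$, so $\phi$ is the identity.
\end{proof}

\subsubsection{Ellipsoids of revolution}

\begin{corollary}
Theorem \ref{thm:near} applies to the Laplacian of every non-spherical ellipsoid of revolution in $\bbR^3$, with $J=[\frac14,1]$.
\end{corollary}

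\begin{proof}
Up to scaling, the metric is $(1+k\cos^2u)\,du^2+\cos^2u\,d\theta^2$ with $k>-1$, $k\ne0$. There are two sheets, one for each sign of $\xi_\theta$. On each of them $K_0$ is homogeneous of degree two, and its unit level curve is $(I_1,I_2)=(p,f(p))$, $0<p<1$, where
\[
f(p)=\frac1\pi\int_{p^2}^1\frac{\sqrt{(1+kw)(w-p^2)}}{w\sqrt{1-w}}\,dw .
\]
A direct computation gives
\[
T(p):=f-pf'=\frac1\pi\int_{p^2}^1\sqrt{\frac{1+kw}{(w-p^2)(1-w)}}\,dw
=\frac{2\sqrt{1+k}}\pi\,\mathbf E(z),\qquad z=\frac{k(1-p^2)}{1+k}.
\]
Hence $f''=-T'/p$ is a non-zero constant multiple of $\mathbf E'(z)$. Both $T$ and $f''$ are analytic and non-zero near $[0,1]$. So $K_0$ extends analytically to a neighborhood of the closure of each sheet, and its level curves have non-zero curvature. This gives $\det K_0''\ne0$ and (T2).

If (T1) failed, then by homogeneity $f'=-\omega_1/\omega_2$ would be an algebraic function of $x=I_2/I_1=f/p$. The same would be true of its derivative, and we have
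\[
\frac{dx}{dp}=-\frac T{p^2},\qquad\frac{df'}{dx}=-\frac{p^2f''}T .
\]
Continue analytically towards a complex point $p_0$ with $p_0^2=-1/k$, where $z=1$. There $T$ has a finite non-zero limit, while $\mathbf E'(z)\sim\frac14\log(1-z)$. So $x$ tends to a limit $x_0$, with $|x-x_0|$ comparable to $|p-p_0|$, and $|df'/dx|$ is comparable to $|\log|x-x_0||$. By Puiseux's theorem an algebraic function cannot grow in this way. Thus (T1) holds, and $B$ is finite by Lemma \ref{lem:rigid}.
\end{proof}

\subsection{Elliptic closed geodesics}

We now drop all assumptions of near integrability. Call a closed geodesic $\gamma$ \emph{elliptic} if the eigenvalues $e^{\pm2\pi i\alpha_j}$, $2\le j\le n$, of its linear Poincar\'e map are simple and of modulus one. Call it \emph{non-resonant} if $1,\alpha_2,\dots,\alpha_n$ are rationally independent.

In that case there are symplectic coordinates $(\theta_1,I_1,y,\eta)$ near the unit speed orbit in $T^*M$ such that, with $I_j=\frac12(y_j^2+\eta_j^2)$ for $j\ge2$, the Taylor series of $H=|\xi|^2$ along the orbit is a formal power series $K_\gamma(I)$; see \cite{Gui}. This Birkhoff normal form is centered at $I_\gamma=(\operatorname{length}(\gamma)/2\pi,0,\dots,0)$ and is homogeneous of degree two. The usual \emph{twist condition} is $\det K_\gamma''(I_\gamma)\ne0$. Definition \ref{def:trans} makes sense for $K_\gamma$.

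\begin{theorem}\label{thm:geod}
Suppose that $(M,g)$ has a non-resonant elliptic closed geodesic whose Birkhoff normal form satisfies the twist condition and is transcendental. Then the conclusions of Corollary \ref{cor:qe} hold for $g$, and for every smooth metric in a $C^\ell$ neighborhood of $g$, for some finite $\ell$.
\end{theorem}

\begin{proof}
Choose $r$ such that $K_\gamma$ satisfies \eqref{eq:quant} at $I_\gamma$. Let $\ell=\ell(n,r+1)$ be as in Theorem \ref{thm:kam}, and put $q=3\ell+1$. Let $K_0$ be the Taylor polynomial of $K_\gamma$ of degree $q-1$. By the twist condition, $\nabla K_0$ is a diffeomorphism near $I_\gamma$.

Let $\calB$ be the ball of radius $\varrho$ centered at $I_\gamma+(0,2\varrho,\dots,2\varrho)$. On $\bbT^n\times\calB$ use symplectic polar coordinates in the planes $(y_j,\eta_j)$. Each derivative in $I$ costs at most a factor $\varrho^{-1}$, so
\[
\norm{H-K_0}_{C^\ell(\bbT^n\times\calB)}=O(\varrho^{q-\ell})=O(\varrho^{2\ell+1}).
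\]
Put $\delta=\varrho^2$ and fix $\varrho$ so small that this norm is at most $\frac12\delta^\ell$. In the same coordinates, Theorem \ref{thm:kam} then applies to $g$ and to all metrics sufficiently close to $g$ in $C^\ell$.

For small $\varrho$ the resulting KAM families have $|E|>0$. At every point of $E$, the $(r+1)$-jet of $K$ is within $O(\varrho)$ of that of $K_\gamma$ at $I_\gamma$. By \eqref{eq:quant} the families are transcendental, and Corollary \ref{cor:qe} applies.
\end{proof}

The proof used only the twist condition, the inequalities \eqref{eq:quant} at $I_\gamma$, and the absence of resonances up to an order depending on $n$ and $r$. This leads to our last result.

\begin{corollary}\label{cor:open}
On every closed manifold of dimension $n\ge2$ there is a non-empty $C^\infty$ open set of metrics for which no eigenbasis of the Laplacian is quantum ergodic. It is $C^\infty$ dense in the set of metrics that have an elliptic closed geodesic.
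\end{corollary}

\begin{proof}
Metrics with an elliptic closed geodesic exist: on an embedded $S^1\times D^{n-1}$ take $(1-\sum\alpha_j^2y_j^2)\,dt^2+|dy|^2$, with small distinct $\alpha_j>0$. So it suffices to prove density.

We first exhibit one homogeneous function that satisfies (T1). Write $I=(I_1,I')$ and $x=I'/I_1$, and take
\[
\sqrt K=I_1f(x),\qquad f(x)=\sum_{j=2}^n\big(e^{x_j}+e^{\sqrt2\,x_j}\big).
\]
The gradient of $K$ is proportional to $(f-x\cdot\nabla f,\nabla f)$. The $2n-1$ functions $x,f,\nabla f$ are algebraically independent, so (T1) holds. Fix $r\ge n+1$ such that the first inequality in \eqref{eq:quant} holds for this example at $x=0$, with some $c>0$.

Now let $\gamma$ be a primitive elliptic closed geodesic. By homogeneity, a normal form centered at $I_\gamma$ is determined by its unit level set $I_1=\Phi(I')$. The non-constant Taylor coefficients of $\Phi$ are the Birkhoff invariants of the Poincar\'e map, and as such they can be arbitrary. Consider the $(r+1)$-jets of $\Phi$ for which one of our conditions fails.

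The failure of the twist condition, and the failure of the first inequality in \eqref{eq:quant} for all $c>0$, are algebraic conditions on the jet. They define proper subsets, in the second case because of a suitable multiple of the example above. The second inequality fails only if the level set has contact of order $r$ with a tangent line. The tangent directions form a compact family of dimension $n-2$, and each imposes $r-1>n-2$ independent conditions. So the bad jets form a closed nowhere dense set.

Hence the conditions used in the proof of Theorem \ref{thm:geod} hold on an open, dense, conjugation-invariant set of elliptic jets of Poincar\'e maps, of a fixed finite order. By the theorem of Klingenberg and Takens \cite{KT}, an arbitrarily $C^\infty$ small change of the metric, preserving $\gamma$ and its length, brings the jet of the Poincar\'e map into any such set. The new metric has a whole neighborhood on which Corollary \ref{cor:qe} applies.
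\end{proof}

\begin{remark}
On a closed surface, a $C^2$ dense set of metrics either are Anosov or have an elliptic closed geodesic \cite{CM}. Anosov metrics form an open set, and they are quantum ergodic by the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere. So there is a $C^\infty$ open, $C^2$ dense set of metrics on every closed surface on which the Laplacian is quantum ergodic if and only if the geodesic flow is Anosov.
\end{remark}

\end{document}
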